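\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\title{Scattering from infinity with large data for the Einstein vacuum
equations with a translation Killing field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}
\maketitle

\begin{abstract}
We study the scattering problem for the $3+1$ Einstein vacuum equations with a
translation space-like Killing field, that is, for the $2+1$ Einstein equations
coupled to a wave map. We prove that every radiation field with polynomial
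decay, of any size and without symmetry, is emitted by a future geodesically
complete solution. It is emitted by an asymptotically flat solution if and only
if a Hill equation, whose potential is the energy radiated in each direction,
has discriminant less than $2$. A sharp bound on the radiated mass follows. The
difficulty is that radiation changes the geometry at space-like infinity at
leading order. We construct the solution backwards in a synchronous gauge, where
this effect is explicit, and we detect the obstruction through the holonomy of
large circles.
\end{abstract}

\section{Introduction}

The subject of this paper is the following question: which gravitational signals
can a vacuum space-time with a translation Killing field send to null infinity?
We assume neither smallness nor a second symmetry.

Let $\q M\simeq\R^3$. A metric on $\q M\times\R_z$ for which $\partial_z$ is a
space-like Killing field has the form
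\begin{equation}\label{lift}
\mathbf g=e^{-2\gamma}g+e^{2\gamma}(dz+A)^2 .
\end{equation}
By \cite{Mo}, it is Ricci flat if and only if $dA=e^{-4\gamma}\star d\omega$ for
some function $\omega$, and $g$ and $\phi=(\gamma,\omega)$ solve
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\Box_g\phi+g^{\mu\nu}\Gamma(\phi)(\partial_\mu\phi,\partial_\nu\phi)=0,\\
\Ric_{\mu\nu}=\langle\partial_\mu\phi,\partial_\nu\phi\rangle .
\end{array}\right.
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the hyperbolic metric
$2d\gamma^2+\frac12e^{-4\gamma}d\omega^2$ and $\Gamma$ denotes its Christoffel
symbols. We use the disc model, in which this metric is
$(1-|\phi|^2/2)^{-2}|d\phi|^2$ and $\Gamma(0)=0$.

With an additional rotation symmetry, \eqref{sys} has been studied for large
data by Berger, Chru\'sciel and Moncrief \cite{BCM}, and in the equivariant case
by Andersson, Gudapati and Szeftel \cite{AGS}. Ashtekar, Bi\v{c}\'ak and Schmidt
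\cite{ABS} defined null infinity and the radiated energy for \eqref{sys},
starting from the rotationally symmetric Einstein--Rosen waves. Without this
symmetry, Huneau proved that small polarized perturbations of Minkowski
space-time exist for an exponential time \cite{H1}, and then for all time
\cite{H2}. She notes in \cite{H2} that the proof extends to the unpolarized
case. To our knowledge, the asymptotically flat solutions which are known to be
future complete are all either small or rotationally symmetric.

In $3+1$ dimensions, solutions with prescribed behaviour at infinity have been
constructed for wave equations with a weak null structure by Lindblad and Schlue
\cite{LS} and by Yu \cite{Yu}, and for the Einstein equations in
\cite{CP,DHR,KK}, among others. These results do not apply to \eqref{sys}, where
waves decay only like $t^{-1/2}$ and the asymptotic geometry depends on the
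solution. We will see that the answer is also of a different nature: there is a
sharp nonlinear restriction on the scattering data.

\subsection{Asymptotic flatness and radiation fields}

In two space dimensions, energy is seen at infinity as a conical defect
\cite{AV}.

\begin{df}\label{defaf}
A solution of \eqref{sys} is \emph{asymptotically flat with angle}
$2\pi\alpha>0$ if it has a smooth space-like Cauchy surface $\Sigma\simeq\R^2$,
with induced metric $\bar g$, second fundamental form $K$ and unit normal $n$,
and polar coordinates $(R,\vartheta)$ near infinity, such that for some
$\delta>0$ the quantities
\[
\bar g-(dR^2+\alpha^2R^2d\vartheta^2),\qquad RK,\qquad\phi,\qquad R\,n\phi
\]
are $O(R^{-\delta})$ in the frame $(\partial_R,R^{-1}\partial_\vartheta)$,
together with their derivatives along $R\partial_R$ and $\partial_\vartheta$.
\end{df}

\begin{df}\label{defrad}
Let $\psi:\R\times\mathbb S^1\to\R^2$ be smooth. A solution of \eqref{sys}
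\emph{radiates} $\psi$ if it contains a region with coordinates $u\in\R$,
$\theta\in\mathbb S^1$, $r>r_0(u)$ such that, with $t=u+r$ increasing to the
future,
\begin{equation}\label{asym}
\begin{split}
\phi&=r^{-1/2}\psi(u,\theta)+O(r^{-1/2-\delta}),\\
g&=-dt^2+dr^2+(r+h(u,\theta))^2d\theta^2+du\cdot O(r^{-1})+O(r^{-1-\delta})
\end{split}
\end{equation}
for some $\delta>0$ and some smooth $h$. The remainders are measured in the
coframe $(dt,dr,rd\theta)$, locally uniformly in $u$, and can be differentiated
along $\partial_u$, $r\partial_r$, $\partial_\theta$. We also require that
$\partial_uh\to0$ as $u\to+\infty$, and that for each $u$ the circles of
constant $(u,r)$ are acausal for $r$ large.
\end{df}

A metric in Bondi form takes the form \eqref{asym} after a shift of $r$, and its
mass aspect is $2\partial_uh-1$. The condition on $\partial_uh$ says that all the
energy is eventually radiated, and that $\psi$ is read in an inertial frame of
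the final Minkowski space-time. We will consider radiation fields which satisfy,
for some $\kappa>0$ and all $j,l$,
\begin{equation}\label{decay}
|\partial_u^j\partial_\theta^l\psi|\le C_{j,l}
\begin{cases}(1+|u|)^{-2\kappa-j},&u\ge0,\\
(1+|u|)^{\frac12-2\kappa-j},&u\le0.\end{cases}
\end{equation}
We may and will assume $\kappa<\frac18$. The energy radiated in the direction
$\theta$ is proportional to
\begin{equation}\label{defb}
b(\theta)=2\int_{\R}|\partial_u\psi(u,\theta)|^2du .
\end{equation}

\subsection{The exterior metric and Hill's equation}

The Einstein equations force $\partial_u^2h=-|\partial_u\psi|^2$, so that
$h\sim\frac12bu$ as $u\to-\infty$. Outside the light cone we therefore expect
the metric to approach
\begin{equation}\label{gb}
g_b=-dt^2+dr^2+\Big(r+\frac{b(\theta)}2u\Big)^2d\theta^2,\qquad u=t-r .
\end{equation}
This family of flat metrics is due to Huneau \cite{H1}. So is the technique,
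which we use, of integrating the radiated energy along a transport equation and
placing the result in the background metric. For Einstein--Rosen waves, $b$ is
the constant $1-\alpha^2$, and in particular $b<1$.

For a general continuous $b\ge0$, the holonomy of $g_b$ is described by Hill's
equation
\begin{equation}\label{hill}
4Y''+(1-b(\theta))Y=0 .
\end{equation}
The role of this equation for flat $2+1$ metrics is known from the work of
Barnich and Oblak \cite{BO}. Let $\Delta(b)$ be its discriminant, that is, the
trace of its monodromy over $[0,2\pi]$. If $(Y,2Y')$ is proportional to
$(\sin\varphi,\cos\varphi)$, then
\begin{equation}\label{prufer}
2\varphi'=1-b\sin^2\varphi,\qquad\text{and we set}\qquad
\alpha(b)=\lim_{\theta\to\infty}\frac{2\varphi(\theta)}{\theta}\in[0,1].
\end{equation}
We will use the following facts of Floquet theory (see \cite{MW}).
\begin{itemize}
\item $\alpha(b)$ depends continuously on $b$, and equals $1$ only for $b=0$.
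\item $\alpha(b)>0$ if and only if $\Delta(b)<2$. Equivalently, the lowest
eigenvalue of $-4\partial_\theta^2+b$ on $\mathbb S^1$ is less than $1$.
\item In this case $\Delta(b)=2\cos(\pi\alpha(b))$, and \eqref{hill} has a
complex solution $Y$ with $\operatorname{Im}(\bar YY')=\frac12$, whose modulus is
periodic and whose argument increases by $\pi\alpha(b)$ over a period.
\end{itemize}

\subsection{Some basic tools}

\paragraph{Coordinates and weights}
On $\R^{1+2}$, with Minkowski metric $\eta$ and wave operator
$\Box=-\partial_t^2+\partial_1^2+\partial_2^2$, we write $r=|x|$, $u=t-r$,
$v=t+r$ and $e=r^{-1}\partial_\theta$. We fix a smooth non-increasing function
$m(u)$, equal to $1$ for $u\ge0$ and to $-u$ for $u\le-2$, and we set
\[
\rho=(1+u^2)^{1/2},\qquad y=\frac mt,\qquad w_a=y^at^{-\kappa}.
\]
We work in regions $\{0<y<y_0\}$ with $y_0$ small, and we decrease $y_0$ when
needed. These are future sets for $\eta$, in which
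\begin{equation}\label{triv}
r\le2t,\qquad m\lesssim\rho\lesssim t,\qquad t^{-1}\le y\lesssim\rho/t .
\end{equation}

\paragraph{Vector fields}
Let $Z$ range over the translations, the rotation, the boosts and
$S=t\partial_t+r\partial_r$. From now on, $f=O(w)$ means that
$|Z^If|\le C_Iw$ for every product $Z^I$ of these fields. For tensors this refers
to Cartesian components. One obtains the same notion by using the fields
$S,\partial_\theta,\rho\partial_t$ in $\{r\ge t/4\}$ and the fields
$t\partial_\mu$ in $\{r\le t/2\}$. We denote by $\q S$ the class of functions
which are $O(w_a)$ for every $a$. Since $\rho^{-1}\lesssim(ty)^{-1}$, this class
can be defined with the fields $t\partial_\mu$ everywhere.

\paragraph{Null forms}
For $r\ge t/4$ we have
$\partial_\mu=(\partial_\mu u)\partial_t+t^{-1}\sum O(1)Z$, while $\rho\sim t$
for $r\le t/2$. Thus $f=O(B)$ implies $\partial f=O(B/\rho)$. Moreover, suppose
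that $f_1=O(B_1)$, that $k^{\mu\nu}=O(A)$, and that $k^{uu}:=k(du,du)=O(A')$ for
$r\ge t/4$. Then
\begin{equation}\label{null}
\partial_\mu(k^{\mu\nu}\partial_\nu f)=O(DB),\qquad
k^{\mu\nu}\partial_\mu f\,\partial_\nu f_1=O(DBB_1),\qquad
D=\frac{A'}{\rho^2}+\frac A{t\rho}.
\end{equation}

\paragraph{Backward $L^\infty-L^\infty$ estimate}
The next statement is proved in Appendix \ref{appwave}.

\begin{prp}\label{wave}
Let $a>a'\ge\frac12$ and $F=O(w_a/(t\rho))$. The advanced solution $\Box^{-1}F$
of $\Box f=F$ is well defined, and $\Box^{-1}F=O(w_{a'})$.
\end{prp}

\paragraph{Integration from time-like infinity}
We set $\q If(t,x)=\int_t^\infty f(s,x)ds$. For $j\ge1$, this operator maps
$t^{-j-1}\q S$ to $t^{-j}\q S$, because $w_a$ decreases along $\partial_t$. We
need a more precise result.

\begin{lm}\label{ode}
Let $c\ge1$. We have the implications
\begin{align}
f=O(\rho^{-2-\kappa}w_c)&\ \Longrightarrow\ \q I^2f=O(w_c),\label{ode1}\\
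f=O(t^{-1}\rho^{-1-\kappa}w_c)&\ \Longrightarrow\ \q I^2f=O(w_{c+\kappa}),
\label{ode2}\\
f=O(t^{-1}\rho^{-1-2\kappa}y)&\ \Longrightarrow\ \q I^2f=O(w_{1+\kappa}).
\label{ode3}
\end{align}
For the conclusions in $\{r\ge t/4\}$, the hypotheses are needed only for
derivatives along $S$, $\partial_\theta$ and $\rho\partial_t$.
\end{lm}

\begin{proof}
Let a prime denote evaluation at $(s,x)$, $s\ge t$. Distinguishing the signs of
$u$ and $u'$, we find $(s-t)+\rho\lesssim m\rho'/m'$. Hence
\[
|\q I^2f|+\rho|\q If|\lesssim m\int_t^\infty\frac{\rho'}{m'}|f'|\,ds .
\]
Since $c\ge1$, we have $w_c'/m'\le(t/s)\,w_c/m$. We also have
\[
\int_t^\infty(\rho')^{-1-\kappa}ds\lesssim1,\qquad
\int_t^\infty s^{-2}(\rho')^{-\lambda}ds\lesssim t^{-1-\lambda}
\quad(0<\lambda<1).
\]
This gives the bounds $w_c$, $t^{-\kappa}w_c$ and $yt^{-2\kappa}$ in the three
cases, and $\rho^2|f|$ obeys the same bounds. We conclude for the undifferentiated
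quantities with $t^{-1}\le y$. For derivatives in $\{r\ge t/4\}$, we use
$\partial_t\q I=-1$, $\partial_\theta\q I=\q I\partial_\theta$ and
$S\q I=\q I(S+1)$. In $\{r\le t/2\}$, each spatial derivative commutes with
$\q I$ and gains a factor $s^{-1}\le t^{-1}$.
\end{proof}

\subsection{Main result}

\begin{thm}\label{main}
Let $\psi$ satisfy \eqref{decay}, and let $b$ be given by \eqref{defb}.
\begin{enumerate}
\item There is a smooth globally hyperbolic solution of \eqref{sys}, with Cauchy
surface $\R^2$, which radiates $\psi$, and for which both $g$ and the vacuum
metric $\mathbf g$ are future causally geodesically complete.
\item If $\Delta(b)<2$, this solution can be chosen asymptotically flat, with
angle $2\pi\alpha(b)$.
\item Conversely, if an asymptotically flat solution with angle $2\pi\alpha$
radiates $\psi$, then $\alpha\le\alpha(b)$. In particular $\Delta(b)<2$.
\end{enumerate}
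\end{thm}

The radiated energy and momentum per unit length are, up to a factor $8\pi G$,
\[
\q E=\iint|\partial_u\psi|^2du\,d\theta,\qquad
\q P=\iint|\partial_u\psi|^2e^{i\theta}du\,d\theta .
\]

\begin{cor}\label{mass}
If an asymptotically flat solution with angle $2\pi\alpha$ radiates a field
satisfying \eqref{decay}, then
\[
\sqrt{\q E^2-|\q P|^2}\le4\cos\frac{\pi\alpha}2<4 .
\]
For every $\alpha\in(0,1)$ the first inequality is sharp, even among future
complete solutions with $\q P=0$.
\end{cor}

\paragraph{Comments on Theorem \ref{main}}
\begin{itemize}
\item Any polynomial rate of decay is allowed as $u\to+\infty$. This includes the
tail $u^{-1/2}$ of linear waves with compactly supported data. As
$u\to-\infty$, the exponent $\frac12$ in \eqref{decay} is the threshold for
finite energy.
\item The condition $\Delta(b)<2$ is not a smallness condition. A sufficiently
narrow beam satisfies it whatever its energy, as formula \eqref{series} shows.
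\item Einstein--Rosen waves have $\q E<\pi$. Two opposite narrow beams can carry
any energy $\q E<4$ with $\q P=0$. Thus the cylindrical bound fails without
rotation symmetry, and the optimal bound in the rest frame is $1/(2\pi G)$ per
unit length.
\item The third statement assumes neither completeness nor any information
between the Cauchy surface and null infinity. Its proof uses the monotonicity of
holonomy under the dominant energy condition. This principle is due to Carroll,
Farhi, Guth and Olum \cite{CFGO} for point particles and to Menotti and Seminara
\cite{MS} for general matter. We prove the version that we need.
\item We do not prove uniqueness or past completeness of our solutions. Whether
all large asymptotically flat data have a complete development remains open.
\end{itemize}

In Section \ref{struct} we write the equations in a synchronous gauge. In Section
\ref{secproof} we reduce Theorem \ref{main} to five propositions and deduce
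Corollary \ref{mass}. In Sections \ref{secapp} and \ref{secexact} we construct an
approximate solution and correct it to an exact one. Section \ref{secgeo} deals
with geodesics, Section \ref{secext} with space-like infinity, and Section
\ref{sechol} with the necessity of the condition on $b$.

\section{Structure of the equations}\label{struct}

\subsection{The synchronous gauge}

We look for an approximate solution of the form $g=-dt^2+|E\,dx|^2$, where
$E(t,x)$ is a $2\times2$ matrix close to the identity $I$. Let
$\phi_A=(E^{-1})^i{}_A\partial_i\phi$ and
\[
\q R_{AB}=\frac12\Big(\langle\partial_t\phi,\partial_t\phi\rangle
+\sum_C\langle\phi_C,\phi_C\rangle\Big)\delta_{AB}-\langle\phi_A,\phi_B\rangle,
\qquad \q Q(\phi,E)=\q RE .
\]
The spatial part of the stress-energy tensor is the cofactor matrix of $\q R$. In
three dimensions, the spatial part of the Einstein tensor is the cofactor matrix
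of the Jacobi operator $X\mapsto\Riem(X,\partial_t)\partial_t$. We will therefore
solve the Jacobi equation and the wave map equation, whose residuals are
\begin{align*}
\q F(\phi,E)&=\partial_t^2E+\q Q(\phi,E),\\
\q W(\phi,E)&=\Box\phi+\partial_\mu(k^{\mu\nu}\partial_\nu\phi)
+(\eta^{\mu\nu}+k^{\mu\nu})\Gamma(\phi)(\partial_\mu\phi,\partial_\nu\phi).
\end{align*}
Here $k^{\mu\nu}=(\det E)g^{\mu\nu}-\eta^{\mu\nu}$. The constraint equations will
be recovered afterwards.

\subsection{The background}

Let $\chi=\chi(r/t)$ vanish for $r\le t/4$ and equal $1$ for $r\ge t/2$. We set
\[
h=-\int_u^\infty(u'-u)|\partial_u\psi(u',\theta)|^2du',\qquad
\phi_0=\chi r^{-1/2}\psi,\qquad E_0=I+\chi\frac hr\,e\otimes e .
\]
The corresponding metric is $g_0=-dt^2+dr^2+(r+\chi h)^2d\theta^2$. By
\eqref{decay},
\begin{equation}\label{size0}
\phi_0=O(y^{1/2}\rho^{-2\kappa}),\qquad E_0-I=O(y),\qquad
h=\tfrac12bu+O(m^{1-4\kappa})\ \text{ for }u\le0 .
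\end{equation}

\begin{lm}\label{base}
We have $\q W(\phi_0,E_0)=O(w_{\frac12+\kappa}/(t\rho))$ and
$\q F(\phi_0,E_0)=O(t^{-1}\rho^{-1-2\kappa}y)$.
\end{lm}

\begin{proof}
Where $\chi=1$, we have $\Box\phi_0=r^{-5/2}(\frac14\psi+\partial_\theta^2\psi)$.
Elsewhere $\rho\sim t$. Hence $\Box\phi_0=O(t^{-2}y^{1/2}\rho^{-2\kappa})$. For
$E_0$ we have $k=O(y)$ and $k^{uu}=0$, so by \eqref{null} the other terms of
$\q W$ are $O(y^{3/2}\rho^{-2\kappa}/(t\rho))$. By \eqref{triv}, both bounds are
$O(y^{1/2}t^{-2\kappa}/(t\rho))$, which proves the first estimate. Next,
\[
\partial_\mu\phi_0=(\partial_\mu u)\chi r^{-1/2}\partial_u\psi
+O(t^{-1}y^{1/2}\rho^{-2\kappa}).
\]
Thus, up to terms $O(t^{-1}\rho^{-1-4\kappa}y)$, both $\q Q(\phi_0,E_0)$ and
$-\partial_t^2E_0$ are equal to $\chi r^{-1}|\partial_u\psi|^2e\otimes e$.
\end{proof}

\subsection{The null structure}

We call $(\phi,E)$ \emph{admissible} if $\phi=\phi_0+O(w_{1/2})$ and
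$E=E_0+O(w_1)$. For such a pair,
\begin{equation}\label{adm}
\phi=O(y^{1/2}\rho^{-\kappa}),\qquad E-I=O(y),\qquad k=O(y),\qquad
k^{uu}=O(w_1).
\end{equation}
The only component of $E$ which multiplies two transversal derivatives of $\phi$
is $E_{rr}=\partial_r\cdot E\partial_r$, and its own source is a null form. To
record this, let $\q H_a$ be the class of matrices $H$ such that
\[
H=O(w_{a+\frac12}),\qquad H_{rr}=O(w_{a+\frac12+\kappa})\ \text{ for }r\ge t/4 .
\]

\begin{lm}\label{diff}
Let $a\ge\frac12$, and let $\delta$ denote the difference between two admissible
pairs.
\begin{enumerate}
\item If $\delta\phi=O(w_a)$ and $\delta E=0$, then
$\delta\q W=\Box\delta\phi+O(w_{a+\kappa}/(t\rho))$ and
$\q I^2\delta\q Q\in\q H_a$.
\item If $\delta\phi=0$ and $\delta E\in\q H_a$, then
$\delta\q W=O(w_{a+\kappa}/(t\rho))$ and $\q I^2\delta\q Q\in\q H_{a+\kappa}$.
\end{enumerate}
\end{lm}

\begin{proof}
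We use $y\rho^{-2}\lesssim(t\rho)^{-1}$ throughout.

In the first case, \eqref{null} and \eqref{adm} give
$\partial_\mu(k^{\mu\nu}\partial_\nu\delta\phi)=O(w_{a+\kappa}/(t\rho))$. The
variation of the cubic term is $O(w_{a+1}/(t\rho))$. Moreover
$\delta\q Q=O(\rho^{-2-\kappa}w_{a+\frac12})$. For $E=I$,
\[
2\q Q_{rr}=\langle\partial_t\phi,\partial_t\phi\rangle
-\langle\partial_r\phi,\partial_r\phi\rangle+\langle e\phi,e\phi\rangle
\]
is a null form, and replacing $E$ by $I$ produces a relative error $O(y)$.
Therefore $\delta\q Q_{rr}=O(t^{-1}\rho^{-1-\kappa}w_{a+\frac12})$ for
$r\ge t/4$. In $\{r\le t/2\}$, where $\rho\sim t$, the same bound holds for the
derivatives along $S$, $\partial_\theta$, $\rho\partial_t$. We conclude with
\eqref{ode1} and \eqref{ode2}.

In the second case, $\delta k=O(w_{a+\frac12})$. Since
$k^{uu}=(\det E)(|E^{-T}\partial_r|^2-1)$, we have
\[
\delta k^{uu}=-2\delta E_{rr}+O(w_{a+\frac32})=O(w_{a+\frac12+\kappa}).
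\]
The estimate for $\delta\q W$ follows from \eqref{null} and $\phi=O(y^{1/2})$.
Finally $\delta\q Q=O(\rho^{-2-\kappa}w_{a+\frac32})$, and \eqref{ode1} applies.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{mass}}\label{secproof}

We fix $\psi$ satisfying \eqref{decay}. The first proposition is proved in
Section \ref{secapp}.

\begin{prp}\label{approx}
There is an admissible pair $(\phi_*,E_*)$ such that $\phi_*$ and
$g_*=-dt^2+|E_*dx|^2$ solve \eqref{sys} up to errors in $t^{-2}\q S$.
\end{prp}

We introduce coordinates $\tau>0$, $\sigma\ge0$ by
\begin{equation}\label{tau}
t=\sinh\tau\cosh\sigma,\qquad r=\cosh\tau\sinh\sigma .
\end{equation}
Then $u=\sinh(\tau-\sigma)$, and for $\tau\ge1$ we have
$t\sim e^{\tau+\sigma}$ and $e^{-2\tau}\lesssim y\lesssim e^{-\tau}$. The next two
propositions are proved in Sections \ref{secexact} and \ref{secgeo}.

\begin{prp}\label{exact}
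For $\tau_0$ large, there is a smooth solution of \eqref{sys} in
$\{\tau>\tau_0\}$, for which the level sets of $\tau$ are space-like Cauchy
surfaces, and such that
\begin{equation}\label{final}
g=g_0+O(yt^{-\kappa/2}),\qquad\phi=\phi_0+O(y^{1/2}t^{-\kappa/2}).
\end{equation}
\end{prp}

\begin{prp}\label{complete}
For this solution, $g$ and $\mathbf g$ are future causally geodesically complete.
\end{prp}

The last two propositions are proved in Sections \ref{secext} and \ref{sechol}.

\begin{prp}\label{extend}
Assume $\Delta(b)<2$. For $\tau_1$ large, the region $\{\tau\ge\tau_1\}$ of this
solution is a future set in an asymptotically flat solution with angle
$2\pi\alpha(b)$, in which every future inextendible causal curve enters
$\{\tau\ge\tau_1\}$.
\end{prp}

\begin{prp}\label{necess}
If an asymptotically flat solution with angle $2\pi\alpha$ radiates $\psi$, then
$\alpha\le\alpha(b)$.
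\end{prp}

\begin{proof}[Proof of Theorem \ref{main}]
On compact intervals of $u$ we have $y\sim1/t$, so \eqref{final} implies
\eqref{asym}. By construction $\partial_uh\to0$ as $u\to+\infty$. For $\tau_0$
large, $t$ is a time function in $\{\tau>\tau_0\}$, so the circles of constant
$(u,r)$ are acausal. With Proposition \ref{complete}, this proves the first
statement. All these properties persist in the space-time of Proposition
\ref{extend}, which proves the second statement. The third one is Proposition
\ref{necess}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mass}]
Consider the plane of solutions of $4Y''+Y=0$, whose monodromy is $-1$. By
variation of constants, the monodromy of \eqref{hill} is minus the ordered
exponential of the rank one operators
\[
L(\theta):\ Y\longmapsto\frac{b(\theta)}2\,Y(\theta)\sin\frac{\cdot-\theta}2 .
\]
Taking the trace of its series expansion, we obtain
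\begin{equation}\label{series}
\Delta(b)=-2+\sum_{n\ge2}\ \int\limits_{0<\theta_1<\dots<\theta_n<2\pi}
\sin\frac{\theta_n-\theta_1}2\prod_{j=1}^{n-1}\sin\frac{\theta_{j+1}-\theta_j}2
\prod_{j=1}^n\frac{b(\theta_j)}2\,d\theta_j .
\end{equation}
Every term of the sum is nonnegative, and the term $n=2$ equals
$\frac14(\q E^2-|\q P|^2)$. By Theorem \ref{main},
\[
\tfrac14(\q E^2-|\q P|^2)\le2+\Delta(b)=4\cos^2\frac{\pi\alpha(b)}2
\le4\cos^2\frac{\pi\alpha}2 .
\]
For sharpness, take $\psi$ such that $b$ consists of two equal bumps at
$\frac\pi2$ and $\frac{3\pi}2$, so that $\q P=0$. When their width tends to zero
and $\q E$ stays bounded, the terms $n\ge3$ tend to zero, since two consecutive
angles lie in the same bump. We adjust the amplitude so that
$\Delta(b)=2\cos(\pi\alpha)$. Then $\q E\to4\cos\frac{\pi\alpha}2$, and Theorem
\ref{main} provides the solutions.
\end{proof}

\section{The approximate solution}\label{secapp}

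\subsection{The iteration}

Let $a_n=\frac12+\frac{n\kappa}2$. Starting from $(\phi_0,E_0)$, we define
\[
\phi_{n+1}=\phi_n-\Box^{-1}\q W(\phi_n,E_n),\qquad
E_{n+1}=I-\q I^2\q Q(\phi_{n+1},E_n),
\]
in regions $\{y<y_n\}$ which may shrink with $n$.

\begin{lm}\label{iter}
For all $n\ge0$, the pair $(\phi_n,E_n)$ is admissible and
\[
\q W(\phi_n,E_n)=O\Big(\frac{w_{a_n+\kappa/2}}{t\rho}\Big),\qquad
\phi_{n+1}-\phi_n=O(w_{a_n}),\qquad E_{n+1}-E_n\in\q H_{a_n}.
\]
\end{lm}

\begin{proof}
The second estimate always follows from the first by Proposition \ref{wave}. For
$n=0$, the first one is in Lemma \ref{base}. Since $E_0=I$ for $t\ge4r$, we have
\[
E_1-E_0=-\q I^2\q F(\phi_0,E_0)-\q I^2\big(\q Q(\phi_1,E_0)-\q Q(\phi_0,E_0)\big).
\]
This belongs to $\q H_{1/2}$ by \eqref{ode3} and Lemmas \ref{base} and
\ref{diff}.

Assume the result up to rank $n$. Then $(\phi_{n+1},E_{n+1})$ is admissible. As
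$\Box(\phi_{n+1}-\phi_n)=-\q W(\phi_n,E_n)$, Lemma \ref{diff} gives
$\q W(\phi_{n+1},E_{n+1})=O(w_{a_n+\kappa}/(t\rho))$, which is the first estimate
at rank $n+1$. The same lemma gives
\[
E_{n+2}-E_{n+1}=-\q I^2\big(\q Q(\phi_{n+2},E_{n+1})-\q Q(\phi_{n+1},E_n)\big)
\in\q H_{a_{n+1}}+\q H_{a_n+\kappa}\subset\q H_{a_{n+1}} .\qedhere
\]
\end{proof}

We sum the corrections as in Borel's lemma. Let $\zeta$ be a cut-off equal to $1$
near $0$ and supported in $[0,1)$, and set
\[
(\phi_*,E_*)=(\phi_0,E_0)+\sum_{n\ge0}\zeta(y/\varepsilon_n)\,
(\phi_{n+1}-\phi_n,\,E_{n+1}-E_n).
\]
We choose $\varepsilon_n\le y_{n+1}$ so small that the $n$-th term and its first
$n$ derivatives along the fields $Z$ are bounded by $2^{-n}w_{a_n-1}$. Then
$(\phi_*,E_*)$ is admissible, and for every $n$ it differs from $(\phi_n,E_n)$ by
$O(w_{a_n})$. We also have
\[
\q F(\phi_{n+1},E_{n+1})=\q Q(\phi_{n+1},E_{n+1})-\q Q(\phi_{n+1},E_n).
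\]
Hence both residuals of $(\phi_*,E_*)$ are $O(\rho^{-2}w_{a_n})$ for every $n$,
that is,
\begin{equation}\label{resid}
\q W(\phi_*,E_*),\ \q F(\phi_*,E_*)\in t^{-2}\q S .
\end{equation}

\subsection{The constraint equations}

\begin{proof}[Proof of Proposition \ref{approx}]
We drop the index $*$. Since $\q R$ is symmetric,
\[
\partial_t(E^T\partial_tE-\partial_tE^TE)=E^T\q F-\q F^TE\in t^{-2}\q S .
\]
The Wronskian on the left tends to zero as $t\to\infty$ at fixed $x$. Therefore
the antisymmetric part of $B=(\partial_tE)E^{-1}=O(t^{-1})$ lies in $t^{-1}\q S$.
Let the index $s$ denote the symmetric part. In the coframe $E\,dx$, the Jacobi
operator of $g$ is
\[
-\big((\partial_t^2E)E^{-1}\big)_s-B^TB+B_s^2 ,
\]
which equals $\q R$ modulo $t^{-2}\q S$. Let $\q G$ be the Einstein tensor minus
the stress-energy tensor. We have shown that $\q G_{ij}\in t^{-2}\q S$. The Bianchi
identity and \eqref{resid} give
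\[
(\det E)^{-1}\partial_\mu\big((\det E)\,\q G^\mu{}_\nu\big)
-\tfrac12\q G^{ij}\partial_\nu g_{ij}
=\nabla_\mu\q G^\mu{}_\nu\in t^{-3}\q S .
\]
Moreover $\q G\to0$ as $t\to\infty$ at fixed $x$. Taking $\nu=i$ and applying
$\q I$, we get $\q G^0{}_i\in t^{-2}\q S$. Taking then $\nu=0$, we get
$\q G^0{}_0\in t^{-2}\q S$.
\end{proof}

\section{Energy estimates and the exact solution}\label{secexact}

\subsection{Backward solutions in bounded geometry}

Let $\q N=[\tau_0,\tau_+)\times\Sigma_0$, with $\Sigma_0$ a surface and
$\tau_+\le\infty$. Let $\mathbf e=d\tau^2+\mathbf e_\tau$ be a Riemannian metric
on $\q N$, with connection $\nabla$. In this subsection, \emph{bounded} means
bounded for $\mathbf e$ together with all covariant derivatives. We assume the
following.
\begin{itemize}
\item The slices are complete, their injectivity radius is bounded below, and
their curvature and second fundamental form are bounded.
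\item A Lorentzian metric $g_*=\Omega^2\hat g_*$ and a map $\phi_*$ are given,
with $|\phi_*|\le1$. The quantities $\hat g_*$, $\hat g_*^{-1}$, $d\log\Omega$,
$\phi_*$ are bounded, and $\hat g_*^{-1}(d\tau,d\tau)\le-c<0$.
\item A weight $\varpi\ge1$ is given, with $d\log\varpi$ bounded.
\end{itemize}
We write $\|f(\tau)\|_k=\sum_{j\le k}\|\varpi\nabla^jf\|_{L^2(\mathbf e_\tau)}$.
We use the wave gauge relative to $g_*$, setting
$\xi^\lambda=g^{\mu\nu}\big(\Gamma^\lambda_{\mu\nu}(g)-\Gamma^\lambda_{\mu\nu}(g_*)\big)$
and
\[
P(g,\phi)=\Big(\Ric(g)-\tfrac12\q L_\xi g-\langle d\phi,d\phi\rangle,\ \
\Omega^2\big(\Box_g\phi+g^{\mu\nu}\Gamma(\phi)(\partial_\mu\phi,\partial_\nu\phi)
\big)\Big).
\]
Note that $P(g_*,\phi_*)$ is the error made by $(g_*,\phi_*)$ in \eqref{sys}.

\begin{prp}\label{back}
There is $\Lambda>0$, depending only on the above bounds, with the following
property. Let $F$ satisfy $\|F(\tau)\|_k\le C_{k,N}e^{-N\tau}$ for all $k,N$, and
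vanish near $\tau_+$ if $\tau_+<\infty$. If
\[
\varepsilon=\int_{\tau_0}^{\tau_+}e^{\Lambda(\tau-\tau_0)}\|F(\tau)\|_6\,d\tau
\]
is small enough in terms of these bounds, there is a smooth solution of
\begin{equation}\label{red}
P(g,\phi)=P(g_*,\phi_*)-F
\end{equation}
such that $U=(\Omega^{-2}(g-g_*),\phi-\phi_*)$ satisfies
$\|U\|_7\lesssim\varepsilon$ and $\|U(\tau)\|_k\le C'_{k,N}e^{-N\tau}$. Moreover:
\begin{enumerate}
\item If $F=P(g_*,\phi_*)$, then $(g,\phi)$ solves \eqref{sys}.
\item If $F=0$ for $\tau\ge\tau'$, then $U=0$ for $\tau\ge\tau'$, and $(g,\phi)$
solves \eqref{sys} in every open future set on which $F=P(g_*,\phi_*)$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\hat g=\Omega^{-2}g$. The difference between the connection of $g$ and
$\nabla$ depends only on $\hat g$, $\nabla\hat g$ and $d\log\Omega$. Hence
\eqref{red} has the form
\[
\hat g^{\mu\nu}\nabla_\mu\nabla_\nu U=Q(\cdot,U,\nabla U)+(2F_1,-F_2),\qquad
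Q(\cdot,0,0)=0,
\]
where $F=(F_1,F_2)$, and $Q$ is smooth with uniformly bounded derivatives for
small arguments.

Suppose first that $F$ vanishes near $\tau_+$. We solve backwards with zero data.
We commute the equation with $\nabla^j$, $j\le k$, and use the energy estimate
with multiplier $\varpi^2$ times the unit normal of the slices for $\hat g$. Let
$\q A_k\sim\|U\|_{k+1}$ be the square root of the resulting energy. In the
nonlinear terms, all factors but one carry at most $\frac k2+1$ derivatives of
$U$. For $k\ge6$ they are bounded by $\q A_{k-1}$, by the Sobolev inequality on
the slices. Thus, as long as $\q A_6$ is small,
\[
-\frac d{d\tau}\q A_k\le\Lambda_k(\q A_k+\|F\|_k),\qquad
\q A_k(\tau)\le\Lambda_k\int_\tau^{\tau_+}e^{\Lambda_k(s-\tau)}\|F(s)\|_k\,ds .
\]
Here $\Lambda=\Lambda_6$ depends only on the assumed bounds, and $\Lambda_k$
depends in addition on $\sup\q A_{k-1}$. By continuity, the solution exists down
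to $\tau_0$ with $\q A_6\lesssim\varepsilon$. The other estimates follow by
induction on $k$. For general $F$, we cut $F$ off near $\tau=n$. The estimates are
uniform in $n$, and a subsequence converges in $C^\infty_{\rm loc}$.

Where $P(g,\phi)=0$, the Bianchi identity gives
$\Box_g\xi_\nu+\Ric_\nu{}^\mu\xi_\mu=0$. After multiplication by $\Omega^2$, this
is a linear wave equation with bounded coefficients. In the first case,
\[
\|\xi_\nu(\tau)\|_1\lesssim e^{C(s-\tau)}\|\xi_\nu(s)\|_1
\lesssim e^{C(s-\tau)}\|U(s)\|_2\longrightarrow0\qquad(s\to\tau_+),
\]
so $\xi=0$. In the second case, $\xi=0$ for $\tau\ge\tau'$, and we conclude by
finite speed of propagation.
\end{proof}

\subsection{Proof of Proposition \ref{exact}}

In the coordinates \eqref{tau}, we have
\[
\eta=\Omega^2(-d\tau^2+d\sigma^2+f^2d\theta^2),\qquad
\Omega^2=\cosh^2\tau+\sinh^2\sigma\sim t\rho,\qquad
\frac1{f^2}=\frac1{\sinh^2\sigma}+\frac1{\cosh^2\tau}.
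\]
We take $\mathbf e=d\tau^2+d\sigma^2+f^2d\theta^2$. Near null infinity, this is the
rescaling used by Hintz and Vasy \cite{HV}. For $\sigma\le1$, the metric
$\mathbf e$ is uniformly smooth across the axis. For $\sigma\ge1$, we have
$f\gtrsim1$ and the derivatives of $\log f$ are bounded. So the slices satisfy the
assumptions of Proposition \ref{back}, and $d\log\Omega$ is bounded.

We check that $\Omega^{-2}(g_*-\eta)$ is small. In $\{r\le t/2\}$, the metric
$\mathbf e$ is uniformly equivalent to $t^{-2}(dt^2+dx^2)$, and
$\Omega^{-2}(g_*-\eta)$ has size $O(y)$. In $\{r\ge t/4\}$, a frame of unit size
for $\mathbf e$ is
\[
v(\partial_t+\partial_r),\qquad\rho(\partial_t-\partial_r),\qquad
(t\rho)^{1/2}e .
\]
These fields are combinations of the $Z$ with coefficients $O(1)$. The tensor
$g_*-\eta$ is purely spatial and $O(y)$, and its $rr$ component is $O(w_1)$.
Hence the component of $\Omega^{-2}(g_*-\eta)$ along the first vector taken twice
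is $O(w_1t/\rho)=O(t^{-\kappa})$. The other components are
$O(y(t/\rho)^{1/2})=O(y^{1/2})$. The assumptions on $g_*$ and $\phi_*$ therefore
hold in $\{\tau\ge\tau_0\}$, uniformly for $\tau_0$ large.

Passing from $\mathbf e$ to $t^{-2}(dt^2+dx^2)$, for tensors or for derivatives,
costs only powers of $t/\rho\lesssim e^{2\tau}$. By Proposition \ref{approx}, all
derivatives of $F=P(g_*,\phi_*)$ are thus bounded by $C_Ne^{-N\tau-\kappa\sigma}$
for every $N$. We take $\varpi=(\cosh\sigma)^{\kappa/2}$. Since $f\le e^\tau$, the
hypotheses on $F$ hold when $\tau_0$ is large. Proposition \ref{back} and the
Sobolev inequality give a solution of \eqref{sys} such that $g-g_*$ and
$\phi-\phi_*$ are $O(y^Nt^{-\kappa/2})$ for every $N$. This implies \eqref{final}.
Finally, $\Omega^{-2}g$ is uniformly close to $\Omega^{-2}\eta$. So the slices are
space-like, causal curves parametrized by $\tau$ have bounded speed for
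$\mathbf e$, and the slices are Cauchy surfaces.\qed

\section{Geodesic completeness}\label{secgeo}

\begin{proof}[Proof of Proposition \ref{complete}]
Consider a future directed causal geodesic of $\mathbf g$, with affine parameter
$\lambda$, mass $\mu\ge0$ and conserved momentum $p$ along $\partial_z$. We use the
parameter $ds=e^{2\gamma}d\lambda$, which is comparable to $\lambda$ since $\gamma$
is bounded. The projection $X(s)$ on $\q M$ satisfies
\begin{equation}\label{geo}
\nabla^g_{\dot X}\dot X=p\,dA(\cdot,\dot X)^\sharp-\tfrac12\nabla^gV,\qquad
g(\dot X,\dot X)=-V,\qquad V=\mu^2e^{-2\gamma}+p^2e^{-4\gamma}.
\end{equation}
Geodesics of $g$ satisfy \eqref{geo} with $p=0$ and $V$ constant. In both cases
$|\dot X|\lesssim\dot t$, so it suffices to bound $\dot t$. The constants below may
depend on the geodesic.

Let $\kappa'=\kappa/2$, and let $\dot X_\perp$ be the angular part of the velocity.
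By \eqref{final},
\begin{equation}\label{causal}
V+(1+O(y))|\dot X_\perp|^2=\dot u(\dot t+\dot r)+O(yt^{-\kappa'})\,\dot t^2 .
\end{equation}
If $\dot u<0$, then $\dot t+\dot r>2\dot t$. Hence
$\dot u\ge-Cmt^{-1-\kappa'}\dot t$ in all cases. By Gronwall's lemma, $m$ is
bounded along $X$. Thus $y\lesssim1/t$, and
\begin{equation}\label{causal2}
|\dot u|\le\dot u+Ct^{-1-\kappa'}\dot t,\qquad
V+|\dot X_\perp|^2\lesssim|\dot u|\dot t+t^{-1-\kappa'}\dot t^2 .
\end{equation}
We now estimate the three contributions to $\ddot t$ in \eqref{geo}.
\begin{itemize}
\item The Christoffel symbols of $g_0$ contribute at most
$C(t\rho)^{-1}|\dot X_\perp|^2$, and the remainder in \eqref{final} at most
$Ct^{-1-\kappa'}\dot t^2$.
\item Since $|\partial\phi|\lesssim t^{-1/2}\rho^{-1}$, the potential contributes
at most $Ct^{-1/2}\rho^{-1}V$.
\item We have $|p|\lesssim V^{1/2}$, and $d\omega$ equals $(\partial_t\omega)du$ up
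to an error of size $t^{-3/2}$. The Lorentz force therefore contributes at most
\[
C|p|\,|d\omega\wedge dt\wedge\dot X^\flat|\lesssim
V^{1/2}\big(t^{-1/2}\rho^{-1}|\dot X_\perp|+t^{-3/2}\dot t\big).
\]
\end{itemize}
With \eqref{causal2} and $\rho\lesssim t$, we obtain
\[
\Big|\frac d{ds}\log\dot t\,\Big|\lesssim\rho^{-3/2}|\dot u|+t^{-1-\kappa'}\dot t .
\]
By the first inequality of \eqref{causal2}, the right-hand side is integrable along
$X$. Hence $\dot t$ is bounded.
\end{proof}

\section{The extension to space-like infinity}\label{secext}

In this section $\Delta(b)<2$ and $\alpha=\alpha(b)$. We denote by $\q C_\alpha$
the flat cone
\[
g_\alpha=-dT^2+dR^2+\alpha^2R^2d\vartheta^2,\qquad R>0,\quad
\vartheta\in\mathbb S^1 .
\]
Estimates in $\q C_\alpha$ refer to the coframe $(dT,dR,Rd\vartheta)$ and hold with
all scale invariant derivatives.

\begin{lm}\label{cone}
There is an isometry, commuting with dilations, from a conical neighbourhood of
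$\{u=0\}$ for the metric $g_b$ onto a conical neighbourhood of $\{T=R\}$ in
$\q C_\alpha$. It maps the side $u<0$ to the side $T<R$.
\end{lm}

\begin{proof}
Let $Y$ be the complex solution of \eqref{hill} described after \eqref{prufer},
and let $\ell=(|Y|^2,Y^2)\in\R\times\mathbb C=\R^{1+2}$. For the Minkowski product,
\[
\ell\cdot\ell=0,\qquad\ell'\cdot\ell'=4\big(\operatorname{Im}\bar YY'\big)^2=1,
\qquad\ell'''=(b-1)\ell'+\tfrac12b'\ell .
\]
It follows that $\ell\cdot\ell''=-1$, $\ell'\cdot\ell''=0$ and
$\ell''\cdot\ell''=1-b$. So the vector $n=\ell''+(1-\frac b2)\ell$ satisfies
\[
n\cdot n=n\cdot\ell=-1,\qquad n\cdot\ell'=0,\qquad n'=\tfrac b2\ell' .
\]
For $\Psi=r\ell(\theta)+un(\theta)$, we obtain
\[
\Psi^*\eta=-du^2-2du\,dr+\big(r+\tfrac b2u\big)^2d\theta^2=g_b,\qquad
\Psi\cdot\Psi=r^2-t^2 .
\]
When $\theta$ increases by $2\pi$, the point $\Psi$ is rotated by $2\pi\alpha$. For
$|u|/r$ small, $\Psi$ therefore defines a homogeneous local isometry into
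$\q C_\alpha$. The argument of $Y^2$ is strictly increasing and gains $2\pi\alpha$
over a period, so $\{u=0\}$ is mapped diffeomorphically onto $\{T=R\}$. As this set
is compact modulo dilations, $\Psi$ is injective in a conical neighbourhood.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extend}]
We transport the solution of Proposition \ref{exact} by $\Psi$. By \eqref{size0}
and \eqref{final}, there is $\lambda_0<1$ such that, for every
$\lambda\in(\lambda_0,1)$, it is defined for $\lambda_0\le T/R\le\lambda$ and $R$
large, and satisfies there
\begin{equation}\label{wedge}
g=g_\alpha+O(R^{-\kappa/2}),\qquad\phi=O(R^{-\kappa/2}).
\end{equation}

\paragraph{Extension down to constant $T$}
Fix $\lambda_0<\lambda_1<\lambda_2<1$. Let $\zeta_1(T/R)$ be a cut-off which
vanishes for $T/R\le\lambda_0$ and equals $1$ for $T/R\ge\lambda_1$. Let $\zeta_2$
vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. In
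$\q N=\{0\le T/R<\lambda_2\}$, we define a new approximate solution by
\[
(g_*-g_\alpha,\phi_*)=\zeta_1(T/R)\,\zeta_2(R/R_0)\,(g-g_\alpha,\phi),\qquad
F=\zeta_2(R/2R_0)\,P(g_*,\phi_*).
\]
We apply Proposition \ref{back} with time function $T/R$ and
\[
\mathbf e=(d(T/R))^2+(d\log R)^2+d\vartheta^2,\qquad\Omega=R,\qquad
\varpi=(1+R)^{\kappa/4}.
\]
The source $F$ vanishes for $T/R\ge\lambda_1$, and
$\|F\|_k\lesssim R_0^{-\kappa/4}$ by \eqref{wedge}. So the hypotheses hold for
$R_0$ large. The set $\q N\cap\{T>4R_0\}$ is a future set on which
$F=P(g_*,\phi_*)$. We obtain there a solution of \eqref{sys} which coincides with
the old one for $T/R\ge\lambda_1$. Our solution is thus defined in
$\{4R_0<T\le\lambda R\}$ for each $\lambda<1$, and satisfies \eqref{wedge} with
$\kappa/4$ in place of $\kappa/2$.

\paragraph{The Cauchy surface}
The slice $\{\tau=\tau_1\}$ is asymptotic to the cone $t=r\tanh\tau_1$, which is
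space-like for $g_b$. For $\tau_1$ large, its end is therefore a graph
$T=T_1(R,\vartheta)$ with
\[
\lambda_2R\le T_1\le\lambda_3R,\qquad|dT_1|_{g_\alpha}\le1-c,
\]
for some $\lambda_3<1$ and $c>0$. Let $L$ be large. Choose a smooth function
$\Theta$ with $0\le\Theta'\le1$, such that $\Theta(s)=s$ for $s\le L$ and $\Theta$
is constant for $s\ge2L$. Let $\Sigma$ be the surface obtained from
$\{\tau=\tau_1\}$ by replacing $T_1$ with $\Theta(T_1)$. It is diffeomorphic to
$\R^2$. It is space-like for $L$ large, since $|d\Theta(T_1)|_{g_\alpha}\le1-c$.
The function $T$ is constant on its end, so it satisfies Definition \ref{defaf}
with angle $2\pi\alpha$.

Our space-time is the union of $\{\tau\ge\tau_1\}$ and of
\[
\q V=\{T_1\ge L,\ \Theta(T_1)\le T\le T_1\}\subset\{L\le T\le\lambda_3R\}.
\]
Along causal curves in $\q V$ we have $|dR|\le\lambda_4^{-1}|dT|$ for some
$\lambda_4\in(\lambda_3,1)$, if $L$ is large. Hence every future inextendible
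causal curve leaves $\q V$ and enters $\{\tau\ge\tau_1\}$, and every past
inextendible one reaches $\Sigma$. It remains to add a collar to the past of
$\Sigma$, by local existence.
\end{proof}

\section{Holonomy and the angle}\label{sechol}

\subsection{The rotation number of a loop}

Let $c$ be a closed curve, parametrized by $\theta\in\mathbb S^1$, and let
$(n,\nu,e)$ be a periodic orthonormal frame along $c$, with $n$ future time-like.
We label the null directions by $N=n+\cos\beta\,\nu+\sin\beta\,e$. Such a direction
is parallel along $c$ if and only if
\[
\beta'=-\Phi(\theta,\beta),\qquad\Phi=g(\nabla_\theta N,\partial_\beta N),
\]
where the covariant derivative is taken at fixed $\beta$. We set
$\rot(c)=-\lim_{\theta\to\infty}\beta/\theta$. This number is a non-decreasing
function of $\Phi$, continuous for the uniform norm. It does not change if the
frame is modified by a contractible loop in the Lorentz group.

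If $c$ is space-like, we take for $e$ its unit tangent. Then $\rot(c)$ does not
depend on the parametrization or on the choice of $n$, and changes sign with
$\nu$. If $c$ bounds a disc in a space-like surface, we take for $\nu$ the outward
normal in this surface.

\begin{lm}\label{mono}
Let $c_0$ and $c_1$ be the inner and outer boundaries of an annulus contained in a
space-like Cauchy surface $\Sigma'\simeq\R^2$ of a solution of \eqref{sys}. Then
$\rot(c_0)\ge\rot(c_1)$.
\end{lm}

\begin{proof}
Parametrize the annulus by $(s,\theta)\in[0,1]\times\mathbb S^1$. We extend the
frame of $c_1$ by parallel transport along the lines of constant $\theta$. By
continuity in $s$, it differs on $c_0$ from the frame of $c_0$ by a contractible
loop. In the parallel frame,
\[
\partial_s\Phi=g\big(\Riem(\partial_s,\partial_\theta)N,\partial_\beta N\big).
\]
Let $n'$ be the future unit normal of $\Sigma'$. We write $N$ as a positive multiple
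of $n'+e_1$, where $(e_1,e_2)$ is a positively oriented orthonormal frame of
$\Sigma'$. Then $\partial_\beta N=e_2$ modulo $N$. So $\partial_s\Phi$ is a positive
multiple of
\[
g(\Riem(e_1,e_2)e_1,e_2)+g(\Riem(e_1,e_2)n',e_2).
\]
In three dimensions, the first term is $-G(n',n')$ and the second is
$\pm G(n',e_1)$, where $G$ is the Einstein tensor. Wave maps satisfy the dominant
energy condition, so $\partial_s\Phi\le0$.
\end{proof}

\subsection{Proof of Proposition \ref{necess}}

We work in the chart of Definition \ref{defrad}. The Cartesian components of
$g-\eta$ are $O(r^{-1})$, and only their derivatives in $u$ matter at leading order.
At this order, the term $du\cdot O(r^{-1})$ contributes neither to the curvature nor
to the connection along $\partial_\theta$. We find
\[
\Ric=-\frac{\partial_u^2h}r\,du^2+o(r^{-1}),\qquad
\langle d\phi,d\phi\rangle=\frac{|\partial_u\psi|^2}r\,du^2+o(r^{-1}).
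\]
Since $\partial_uh\to0$ as $u\to+\infty$, this gives
\[
2\partial_uh=b_u(\theta):=2\int_u^\infty|\partial_u\psi|^2du' .
\]
Let $c$ be a circle of constant $(u,r)$. As $r\to\infty$, the frame
$(\partial_t,\partial_r,e)$ becomes orthonormal, and up to errors $o(1)$,
\[
\nabla_\theta\partial_t=\tfrac{b_u}2e,\qquad
\nabla_\theta\partial_r=\big(1-\tfrac{b_u}2\big)e,\qquad
\nabla_\theta e=\tfrac{b_u}2\partial_t-\big(1-\tfrac{b_u}2\big)\partial_r .
\]
Thus $\Phi\to1-b_u\sin^2(\beta/2)$ uniformly. With $\beta=-2\varphi$, the limit
equation is \eqref{prufer} for $b_u$. Whatever the sign of $\nu$, we obtain
\begin{equation}\label{rotc}
|\rot(c)|\longrightarrow\alpha(b_u)\qquad(r\to\infty).
\end{equation}
On the other hand, let $c_R$ be the circle of radius $R$ in $\Sigma$. By Definition
\ref{defaf}, it has $\Phi=\alpha+O(R^{-\delta})$, so $\rot(c_R)\to\alpha$.

To compare the two circles we use a theorem of Bernal and S\'anchez \cite[Theorem
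1.1 and the last remark of Section 4]{BS}: in a globally hyperbolic space-time,
every compact acausal space-like submanifold with boundary, connected or not, lies
in a smooth space-like Cauchy surface.

Fix $r$ large, so that $c$ is acausal. Then $c$ lies in a thin acausal space-like
annulus $\q B$ (see \cite[Section 3]{BS}). The set
$K_0=(J^+(\q B)\cup J^-(\q B))\cap\Sigma$ is compact. For $R$ large, a thin annulus
of $\Sigma$ around $c_R$ does not meet $K_0$, so its union with $\q B$ is acausal.
This union lies in a space-like Cauchy surface $\Sigma'$. The projection
$\Sigma'\to\Sigma$ along a time-like vector field is a diffeomorphism. It is the
identity near $c_R$ and sends $c$ into $K_0$. Hence $c$ lies inside $c_R$ in
$\Sigma'$, and Lemma \ref{mono} gives $\rot(c)\ge\rot(c_R)$.

We let $R\to\infty$, and then $r\to\infty$. By \eqref{rotc}, we obtain
$\alpha(b_u)\ge\alpha$ for every $u$. Finally $b_u\to b$ uniformly as
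$u\to-\infty$, so $\alpha(b)\ge\alpha$.\qed

\appendix

\section{The backward $L^\infty-L^\infty$ estimate}\label{appwave}

\begin{proof}[Proof of Proposition \ref{wave}]
We use the positivity of the fundamental solution and a supersolution. Let
$p=a'+\kappa>\frac12$, fix $\lambda\in(\frac1{4p},\frac12)$, and choose
\[
0<c<\min\big(a-a',\,(1-2\lambda)p\big).
\]
Let $G(u)>0$ be smooth, with $G'<0$, $G=2|u|^{a'}$ for $u\le-1$, and $G=u^{-c}$ for
$u\ge1$. Then $-G'\sim G/\rho$, and $W=v^{-p}G(u)$ satisfies
$w_a\lesssim W\lesssim w_{a'}$. The function $W$ is locally Lipschitz, and in the
sense of distributions
\[
-\Box W=v^{-p}\Big[-G'\Big(\frac{4p}v-\frac1r\Big)+\frac{pG}{rv}\Big].
\]
If $r\ge\lambda v$, the bracket is at least $-G'(4p-\lambda^{-1})/v$. If
$r\le\lambda v$, then $u\ge(1-2\lambda)v\ge1$ for $y_0$ small, and the bracket is at
least $\frac G{rv}\big(p-\frac c{1-2\lambda}\big)$. In both cases
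\begin{equation}\label{super}
-\Box W\gtrsim\frac W{t\rho}\gtrsim\frac{w_a}{t\rho}.
\end{equation}

The advanced solution of $-\Box f=H$ is
\[
\mathsf KH(t,x)=\frac1{2\pi}\int_{|x'-x|<s-t}
\frac{H(s,x')}{\sqrt{(s-t)^2-|x'-x|^2}}\,ds\,dx' .
\]
Let $\zeta_L=\zeta(t/L)$, where $\zeta$ is a non-increasing cut-off equal to $1$ near
$0$. Then
\[
\zeta_LW=\mathsf K(-\zeta_L\Box W)-\mathsf K([\Box,\zeta_L]W).
\]
Fix $(t,x)$ and let $L\to\infty$. The commutator is supported in $s\sim L$. With
$u'=s-t-|x'-x|$, it is bounded by $CL^{-1-p}(1+u')^{-1}$ in the future of $(t,x)$,
and the kernel is bounded by $C(Lu')^{-1/2}$. Its contribution is therefore
$O(L^{\frac12-p})$, which tends to zero. By monotone convergence,
$\mathsf K(-\Box W)=W$.

With \eqref{super}, this shows that $\mathsf KF$ converges absolutely and that
$|\mathsf KF|\lesssim W$. We have $Z\mathsf K(\zeta_LF)=\mathsf K((Z+c_Z)(\zeta_LF))$,
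with $c_S=2$ and $c_Z=0$ for the other fields. So the same bound holds for all the
derivatives $Z^I$, uniformly in $L$, and $\Box^{-1}F=-\mathsf KF=O(w_{a'})$.
\end{proof}

\end{document}
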